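\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb, amsfonts}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{Rem}[Th]{Remark}
\newtheorem{Ex}{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\rs}[1]{Section~\ref{S:#1}}
\newcommand{\rp}[1]{Proposition~\ref{P:#1}}
\newcommand{\re}[1]{(\ref{e:#1})}
\newcommand{\rt}[1]{Theorem~\ref{T:#1}}

\begin{document}

\title{Factoring takes exactly one more layer of products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the depth needed to compute the factors of a complex polynomial
given by an arithmetic circuit of constant product-depth~$\Delta$. Every factor
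has a circuit of polynomial size and product-depth $\Delta+1$. For each
$\Delta\geq 1$ the extra layer is unavoidable: without it, an irreducible factor
of a circuit of size $s$ may require size $s^{\Omega(\log s)}$. Hence circuits
of a fixed depth $D\geq 3$ are never closed under factoring. For instance,
factors of depth three circuits have small circuits of depth five, but in
general not of depth four.
\end{abstract}

\maketitle

\section*{Introduction}

A celebrated theorem of Kaltofen \cite{Kal} says that, in characteristic zero,
the factors of a polynomial of small degree with a small arithmetic circuit
again have small circuits. This closure property is what allows one to turn
circuit lower bounds into deterministic identity tests, and much work has gone
into finding out which restricted classes of circuits share it.

The most studied restriction is on the depth. A circuit of depth two is a sum of
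monomials, and here closure fails. As von zur Gathen and Kaltofen observed
(see \cite{GK}, Example 5.1), the polynomial
\begin{equation}\label{e:sparse}
\prod_{b=1}^k(u_b^m-1)
=\prod_{b=1}^k(u_b-1)\cdot\prod_{b=1}^k(1+u_b+\dots+u_b^{m-1})
\end{equation}
has $2^k$ terms, whereas the last product has $m^k$. Armand et al.\ \cite{ADH}
lifted this example to read-once oblivious branching programs. As it stands, it
says nothing about depth three, since all three products split into linear
factors.

For larger depth the results have been positive. First, Dvir, Shpilka, and
Yehudayoff \cite{DSY}, Oliveira \cite{Ol}, and Chou, Kumar, and Solomon
\cite{CKS} constructed constant-depth circuits for factors under restrictions on
the degrees. (See \cite{KRSV}, Section 1.2, for the closure problem as it stood
after these works.) Second, Bhattacharjee, Kumar, Rai, Ramanathan, Saptharishi,
and Saraf \cite{BKR} removed the restrictions: in characteristic zero, every
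factor of a circuit of depth $D$ has a circuit of polynomial size and depth
$D+O(1)$. All these constructions add layers. To our knowledge, it has not been
decided for any $D\geq 3$ whether the circuits of depth $D$ are themselves
closed under factoring.

We answer this question in the negative for all $D\geq3$, over the complex
numbers, and we find the exact cost of factoring in terms of product-depth. On
the one hand, a factor of $f$ is a small sum of products of polynomials of the
form $f(\lambda x+b)-c$, so one more layer of products is enough (\rt{upper}).
On the other hand, substituting suitable product gates for the $u_b$ in
\re{sparse} gives a factor which needs that layer (\rt{lower}, \rt{factor}).
Thus, for every odd $D\geq 3$, the factors of circuits of depth $D$ can be
computed in polynomial size in depth $D+2$, and in no smaller depth.

Our lower bound is a rank argument. We give the variables lopsided weights, as
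Limaye, Srinivasan, and Tavenas do in \cite{LST} (see also \cite{BDS, AGK}), and
we regard a polynomial as an operator between graded spaces, an idea which we
believe is due to \cite{OA}. We combine this with Kayal's shifted partial
derivatives \cite{Kay}, and with multilinear projection and random restriction
as in \cite{KLSS}. Product gates are handled through their logarithms, following
Shpilka and Wigderson \cite{SW}, and the hard example is built with Saxena's
duality trick \cite{Sa, GKKS}. The upper bound is based on partial fractions; a
related use of the logarithmic derivative appears in \cite{DSS}. In \rs{param}
we discuss how sharp the size bound is, and the last section illustrates the
construction in depth three.


\section{Circuits and weighted rank}\label{S:circuits}

All polynomials have complex coefficients. A {\it circuit} consists of
alternating layers of sum gates and product gates, the output being a sum gate.
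Each gate takes its inputs from the previous layer, or from the variables if it
lies in the bottom layer. A sum gate computes a linear combination of its inputs
plus a constant. The {\it size} is the number of wires, the {\it depth} is the
number of layers, and the {\it product-depth} is the number of layers of
products. A {\it formula} is a circuit in which every gate is used once.

Adding a trivial bottom layer at most doubles the size. So a circuit of
product-depth $\Delta$ may be assumed to have depth $2\Delta+1$. If its size is
$s$, its degree is at most $s^\Delta$. We fix $\Delta\geq 1$, put
$r=2\Delta-1$, and allow all implied constants to depend on $\Delta$. By
{\it interpolation} we mean the fact that each coefficient of a polynomial of
degree at most $n$ in $\tau$ is a linear combination of its values at any $n+1$
distinct complex numbers.

Now consider a finite set $X$ of variables, each of type $y$ or type $z$, and
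the algebra
$$\cA=\C[X]/(x^2\ |\ x\in X).$$
Elements without constant term are nilpotent, so for such $F$ both $\exp(F)$ and
$\log(1+F)$ are polynomials in $F$. Given positive numbers
$\varepsilon_0,\varepsilon_1$, a monomial with $v'$ variables of type $y$ and
$v''$ variables of type $z$ has {\it bidegree} $v=(v',v'')$, degree
$|v|=v'+v''$, and {\it weight} $w(v)=v'\varepsilon_0-v''\varepsilon_1$. We write
$F_v$ for the component of $F$ of bidegree $v$, and $\cA_t$ for the span of the
monomials of weight $t$.

Let $H:\cA^{p'}\to\cA^{p}$ be a linear map which takes $\cA_t^{p'}$ to
$\cA_{t+\omega}^{p}$ for all $t$. Its {\it weighted rank} is
$$\rho(H)=\frac1Z\sum_t e^{t+\omega/2}\,\rank\big(H|_{\cA_t^{p'}}\big),
\qquad\text{where }\ Z=\sum_te^t\dim\cA_t.$$
In particular, $\rho$ is defined for elements of $\cA_\omega$ and for matrices
with entries in $\cA_\omega$, acting by multiplication. It has the following
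properties.
\begin{enumerate}
\item[(R1)] $\rho$ is subadditive and is unchanged by nonzero scalar factors.
Hence the weighted rank of a matrix is at most the sum of the weighted ranks of
its entries.
\item[(R2)] For matrices over $\cA_0$ we have
$\rho(HH')\leq\min\{\rho(H),\rho(H')\}$, and $\rho(H)$ is at most the number of
columns of $H$. If $F\in\cA_0$ and $M$ is a complex matrix, then
$\rho(FM)=\rho(F)\rank M$.
\item[(R3)] If $F\in\cA_\alpha$ and $F'\in\cA_\beta$ involve disjoint sets of
variables, then $\rho(FF')=\rho(F)\rho(F')$. Unused variables do not affect
$\rho$.
\item[(R4)] For any $F\in\cA_\alpha$ and $F'\in\cA_\beta$ we have
$\rho(FF')\leq e^{(\beta-\alpha)/2}$.
\end{enumerate}
The first two are inherited from the usual rank. For (R3), split $\cA$ as a
tensor product: the map becomes a direct sum of tensor products, and both $Z$
and the rank are multiplicative. For (R4), note that on $\cA_t$ multiplication
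by $FF'$ factors through $\cA_{t+\alpha}$.

Finally, for $F\in\cA_\omega$ let $\|F\|$ be the infimum of
$\sum_je^{(\beta_j-\alpha_j)/2}$ over all decompositions
\begin{equation}\label{e:decomp}
F=\sum_jB_jB_j',\qquad B_j\in\cA_{\alpha_j},\quad B_j'\in\cA_{\beta_j},\quad
\alpha_j+\beta_j=\omega.
\end{equation}
This quantity is subadditive, submultiplicative, and unchanged by nonzero scalar
factors. By (R1), (R4), and the decompositions $F\cdot1$ and $1\cdot F$,
\begin{equation}\label{e:norm}
\rho(F)\leq\|F\|\leq e^{-|\omega|/2}.
\end{equation}


\section{Main Theorems}

\subsection{Factors from translates}
We begin with the upper bound. The point is that a factor of $f$ agrees, to high
order, with a product of complex powers of translates of $f$.

\begin{Th}\label{T:upper}
Let $f\in\C[x_1,\dots,x_n]$ have degree $d\geq1$ and let $g$ divide~$f$. Then
$g$ is a linear combination of at most $d^4+1$ products, each having at most
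$d^3$ factors of the form
$$f(\lambda x+b)-c,\qquad \lambda,c\in\C,\quad b\in\C^n.$$
In particular, if $f$ has a circuit of depth $2\Delta+1$ and size $s$, then $g$
has a circuit of depth $2\Delta+3$ and size $O(d^7s)$.
\end{Th}

\begin{proof}
Up to constant factors, $f=\prod f_i^{\mu_i}$ and $g=\prod f_i^{\mu_i'}$, where
the $f_i$ are irreducible and pairwise coprime, $\mu_i\geq1$, and $\mu_i'\geq0$.
Choose $\xi\in\C^n$ at which the leading form of $f$ does not vanish. Then
$f_i(x+\tau\xi)$ has degree $\deg f_i$ in $\tau$ and a constant leading
coefficient. The pairwise resultants of these polynomials with respect to $\tau$
are nonzero polynomials in $x$. So, after moving the origin, we may assume that
$f(0)\neq0$ and that the univariate polynomials $f_i(\tau\xi)$ are pairwise
coprime.

Let $V_i$ be the space of fractions $p(\tau)/f_i(\tau\xi)^d$ with
$\deg p<d\deg f_i$. Consider the power series in $x$
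$$\psi_i(x,\tau)=\log\frac{f_i(x+\tau\xi)}{f_i(\tau\xi)}.$$
The difference $f_i(x+\tau\xi)-f_i(\tau\xi)$ vanishes at $x=0$ and has degree
less than $\deg f_i$ in $\tau$. Therefore the coefficient in $\psi_i$ of any
monomial of degree at most $d$ lies in $V_i$.

The sum $V$ of the spaces $V_i$ is direct. It consists of proper fractions with
a common denominator of degree $l\leq d^2$. Pick distinct numbers
$\tau_1,\dots,\tau_l$ with $f(\tau_j\xi)\neq0$. An element of $V$ vanishing at
all of them is zero, so the evaluations at the $\tau_j$ span the dual of $V$.
Hence there are $c_1,\dots,c_l\in\C$ such that
$$\sum_{j=1}^lc_j\,\psi(\tau_j)=\frac{\mu_i'}{\mu_i}\,\psi(0)
\quad\text{for all $i$ and all }\psi\in V_i.$$
It follows that $\sum_jc_j\sum_i\mu_i\psi_i(x,\tau_j)$ and
$\sum_i\mu_i'\psi_i(x,0)$ agree up to degree~$d$. Exponentiating, we get
\begin{equation}\label{e:powers}
g(x)\equiv g(0)\prod_{j=1}^l
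\left(\frac{f(x+\tau_j\xi)}{f(\tau_j\xi)}\right)^{c_j}
\pmod{(x_1,\dots,x_n)^{d+1}}.
\end{equation}

In \re{powers} replace each binomial series $(1+u)^{c_j}$ by its Taylor
polynomial of order $d$, and split that polynomial into linear factors. The
right hand side becomes a constant multiple $T(x)$ of a product of at most $d^3$
polynomials $f(x+\tau_j\xi)-c$. Since $\deg T\leq d^4$ and $g$ is the part of
$T$ of degree at most~$d$, interpolation expresses $g$ as a linear combination
of $d^4+1$ polynomials $T(\lambda x)$.

For the last claim, the substitution $x\mapsto\lambda x+b$ is absorbed by the
bottom sum gates of the circuit, and the constant $c$ by its output gate.
\end{proof}

\subsection{Sums of independent copies}
The rest of this section is devoted to the lower bound. We will need polynomials
whose high powers have large weighted rank. They come from adding copies of one
polynomial in disjoint sets of variables.

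\begin{Prop}\label{P:copies}
There is an absolute constant $C$ with the following property. Let $W$ be
bihomogeneous of positive degree and weight $\omega$, with $|\omega|\leq1$ and
$\rho(W)\geq1/16$. Let $U$ be the sum of $N$ copies of $W$ in disjoint sets of
variables. If $j\geq1$ and $N\geq Cj^2$, then
$$\rho(U^j)\geq\tfrac12\,e^{-j|\omega|/2}.$$
\end{Prop}

\begin{proof}
Let $\cA$ be the algebra in the variables of $W$, so that $U$ acts on
$\cA^{\otimes N}$. We first degenerate $W$ to an operator of square zero. Say
that a monomial of degree $h$ has class $\lfloor h/\deg W\rfloor$.
Multiplication by $W$ raises the class by one. Write it as $W_0+W_1$, where
$W_0$ vanishes on the odd classes and $W_1$ on the even ones. One of these two
operators, call it $W'$, has $\rho(W')\geq1/32$, and $W'^2=0$. Rescaling class
$c$ by $\tau^{\lfloor c/2\rfloor}$ conjugates $W$ to $W_0+\tau W_1$, and
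rescaling it by $\tau^{\lceil c/2\rceil}$ conjugates $W$ to $\tau W_0+W_1$.
Ranks cannot increase in the limit $\tau\to0$, so it is enough to prove the
bound with $W'$ in place of $W$ in every copy.

The space $\cA$ is a direct sum of $W'$-invariant pieces of two kinds: lines
$\langle F\rangle$ with $W'F=0$, and planes $\langle F,W'F\rangle$, where
$F\in\cA_t$ for some $t$. Give such a line probability $e^t/Z$, and such a plane
probability $e^t(1+e^\omega)/Z$. These numbers add up to one, and the planes
have total probability
$$(e^{\omega/2}+e^{-\omega/2})\,\rho(W')\geq1/16.$$

Accordingly, $\cA^{\otimes N}$ is a direct sum over the choices of one piece in
each factor. On a summand with $n$ planes our operator acts as multiplication by
$\zeta_1+\dots+\zeta_n$ on
$\C[\zeta_1,\dots,\zeta_n]/(\zeta_1^2,\dots,\zeta_n^2)$. Its $j$-th power, from
degree $i$ to degree $i+j$, is $j!$ times the inclusion matrix of the
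$i$-subsets and the $(i+j)$-subsets of an $n$-set. By Gottlieb's theorem
\cite{Go}, this matrix has rank $\min\{\binom ni,\binom n{i+j}\}$. Put
$\pi_n(i)=\binom nie^{\omega i}/(1+e^\omega)^n$ for $i\in\Z$. Choosing the $N$
pieces independently at random, we obtain
\begin{align*}
\rho(U^j)&\geq\mathbb E\sum_i
\min\{e^{j\omega/2}\pi_n(i),\ e^{-j\omega/2}\pi_n(i+j)\}\\
&\geq e^{-j|\omega|/2}\ \mathbb E\sum_i\min\{\pi_n(i),\pi_n(i+j)\}.
\end{align*}

The binomial distribution $\pi_n$ is unimodal, so its total variation distance
from its shift by $j$ is at most $j\max\pi_n$. Its success probability lies in
$[1/4,3/4]$, so $\max\pi_n\leq C_0/\sqrt{n+1}$ with an absolute constant $C_0$.
Thus the last sum is at least $1-C_0j/\sqrt{n+1}$. The number $n$ is itself
binomial, with $N$ trials and success probability at least $1/16$. Hence
$\mathbb E\,(n+1)^{-1}\leq16/N$ and $\mathbb E\,(n+1)^{-1/2}\leq4/\sqrt N$. We
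can take $C=64C_0^2$.
\end{proof}

\subsection{A product gate of weight zero}\label{S:gate}
From now on $k$ is a sufficiently large integer, and
$$m=2^k,\quad L=4m^3,\quad N=m^7,\quad J_1=k^3,\quad J_{i+1}=J_i^{10},\quad
A_i=J_i^3.$$
Only indices $i\leq r+2$ occur, so all $J_i$ and $A_i$ are $k^{O(1)}$. Define
$1=\varepsilon_0>\varepsilon_1>\dots>\varepsilon_r>\varepsilon_{r+1}=0$ by
$$\varepsilon_{i-1}=A_i\varepsilon_i+\varepsilon_{i+1},\qquad 1\leq i\leq r,$$
that is, solve the recurrence backwards from $\varepsilon_r$ and rescale. This
fixes the weights $\varepsilon_0$ and $-\varepsilon_1$ of the variables. Since
$\varepsilon_{i-1}\leq(A_i+1)\varepsilon_i$, we have
\begin{equation}\label{e:eps}
1/\varepsilon_i\leq(J_1\cdots J_i)^4\leq J_i^5,\qquad 1\leq i\leq r.
\end{equation}

Let $U_0$ be a sum of $N$ variables of type $y$, and $U_1$ a sum of $N$
variables of type $z$. For $1\leq i\leq r$ form the product
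$U_i^{A_i}U_{i-1}$, with $U_i$ and $U_{i-1}$ written in disjoint sets of
variables, and let $U_{i+1}$ be the sum of $N$ copies of this product in
disjoint sets of variables. The bidegrees $v_i$ of the $U_i$ satisfy
$v_{i+1}=A_iv_i+v_{i-1}$, so $w(v_i)=(-1)^i\varepsilon_i$. The polynomial
$$q=U_{r+1}$$
has weight zero, degree $\delta=k^{O(1)}$, and $2^{O(k)}$ variables.

\begin{Prop}\label{P:gate}
The following statements hold.
\begin{enumerate}
\item If $1\leq i\leq r$ and $0<|v|\leq A_i$, then $|w(v)|\geq\varepsilon_i$.
For every bidegree $v$, either $w(v)=0$ or $|w(v)|\geq\varepsilon_r$.
\item $\rho(q^L)\geq1/4$.
\item There is a polynomial $a$ in the variables of $q$ which is a product of
$2^{O(k)}$ formulas of depth $r$ and size $2^{O(k)}$, and whose image in $\cA$
is $\exp(q)$.
\end{enumerate}
\end{Prop}

\begin{proof}
(1) By the recurrence, $v_i,v_{i+1}$ is a basis of $\Z^2$. Write
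$v=cv_i+c'v_{i+1}$. Since $0<|v|<|v_{i+1}|$, we must have $c\neq0$ and
$cc'\leq0$. Hence
$|w(v)|=|c\varepsilon_i-c'\varepsilon_{i+1}|\geq\varepsilon_i$. Using the basis
$v_r,v_{r+1}$ we see that every weight is an integer multiple of
$\varepsilon_r$.

(2) We claim that each $U_i$ is the sum of $N$ copies of some $W$ with
$\rho(W)\geq1/16$. Given the claim for $U_i$, \rp{copies} yields
\begin{equation}\label{e:quarter}
\rho(U_i^j)\geq1/4\quad\text{whenever }\ 1\leq j\leq L\ \text{ and }\
j\varepsilon_i\leq1.
\end{equation}
A variable of weight $\omega$ has $\rho=1/(e^{\omega/2}+e^{-\omega/2})$, which
proves the claim for $i=0,1$. If it holds for $i-1$ and $i$, then
$\rho(U_i^{A_i}U_{i-1})\geq1/16$ by (R3) and \re{quarter}, because
$A_i\varepsilon_i\leq\varepsilon_{i-1}\leq1$. This is the claim for $i+1$. Now
take $i=r+1$ and $j=L$ in \re{quarter}.

(3) In this argument ``small'' means $2^{O(k)}$. Call a polynomial
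{\it $i$-simple} if it is a small sum $V=\sum_jp_j(\ell_j)$, where the $p_j$ are
univariate polynomials of small degree and the $\ell_j$ are small formulas of
depth $i$. Let $E_n(u)=\sum_{h\leq n}u^h/h!$. Then $V^n/n!$ is the coefficient
of $\tau^n$ in $\prod_jE_n(\tau p_j(\ell_j))$. For a fixed value of $\tau$ this
product splits into a constant and factors of the form $\ell_j-c$. By
interpolation, every small power of an $i$-simple polynomial has a small formula
of depth $i+2$.

We show by induction on odd $i\leq r$ that $U_{i-1}$ and $U_i$ have small
formulas of depth $i$. This is clear for $i=1$. Suppose it holds for $i$. By
interpolation again, $U_i^{A_i}U_{i-1}$ is a linear combination of $A_i+2$
powers $(U_i+cU_{i-1})^{A_i+1}$, so $U_{i+1}$ is $i$-simple. If $i<r$, then in
the same way $U_{i+2}$ is a small linear combination of powers of copies of the
$i$-simple polynomials $U_{i+1}+cU_i$. So $U_{i+1}$ and $U_{i+2}$ have small
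formulas of depth $i+2$.

In particular, $q$ is $r$-simple. Write $q=\sum_jp_j(\ell_j)$. As $q(0)=0$, we
may assume that no summand has a constant term. If $n$ is the number of
variables of $q$, then $p_j(\ell_j)^{n+1}=0$ in $\cA$. Therefore
$a=\prod_jE_n(p_j(\ell_j))$ has the required properties.
\end{proof}

\subsection{The weight zero part of a small circuit}
For $J\geq1$ we say that $F\in\cA$ is {\it $J$-tame} if
$$\sum_v\|F_v\|\,e^{|v|/J}\leq e^J.$$
The condition gets weaker as $J$ grows. A linear combination of $n$ elements
which are $J$-tame is $(J+\ln n)$-tame. Tameness also survives the passage to
arbitrary polynomials in $F$, as long as the components of low degree have
weights away from zero.

\begin{Prop}\label{P:tame}
Let $F$ be $J$-tame and let $0<\varepsilon\leq1$. Suppose that
$|w(v)|\geq\varepsilon$ whenever $F_v\neq0$ and $0<|v|\leq4J^2$. Then every
polynomial in $F$ is $(65J^4/\varepsilon)$-tame.
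\end{Prop}

\begin{proof}
Put $J'=65J^4/\varepsilon$ and $c_v=\|F_v\|e^{|v|/J'}$ for $v\neq0$. There are
at most $16J^4$ bidegrees with $0<|v|\leq4J^2$. For each of them \re{norm} gives
$c_v\leq e^{-\varepsilon/4}$, and so
$(1-c_v)^{-1}\leq1+4/\varepsilon\leq e^{4/\varepsilon}$. For the remaining ones
we use tameness and $J'\geq2J$:
$$\sum_{|v|>4J^2}c_v\leq e^{-2J}\sum_v\|F_v\|e^{|v|/J}\leq e^{-J}\leq\frac12.$$

A polynomial $F'$ in $F$ is a linear combination of the bihomogeneous elements
$\prod_{v\neq0}F_v^{n_v}$, with each family of exponents $(n_v)$ occurring at
most once. Scalar factors do not increase $\|\cdot\|$, hence
$$\sum_v\|F'_v\|e^{|v|/J'}\leq\sum_{(n_v)}\prod_{v\neq0}c_v^{n_v}
=\prod_{v\neq0}\frac1{1-c_v}\leq2e^{64J^4/\varepsilon}\leq e^{J'}.$$
\end{proof}

We can now describe the weight zero part of a circuit. Up to a negligible error,
it is a short sum of exponentials with exponents and coefficients of low degree.

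\begin{Prop}\label{P:structure}
Consider a circuit with $2\Delta$ layers and $S\leq2^{k^2}$ wires, whose inputs
are arbitrary elements of $\cA$ of degree at most $k^3$. The weight zero part of
its output can be written as
$$R+\sum_{j=1}^{S+1}\exp(P_j)\,Q_j,$$
where $R,P_j,Q_j\in\cA_0$, the $P_j$ have no constant term, $P_j$ and $Q_j$ have
degree at most $m$, and $\|R\|\leq e^{-k^3}$.
\end{Prop}

\begin{proof}
Assign level $1$ to the inputs, and levels $3,5,\dots,r+2$ to the successive
layers of sum gates. The inputs are $J_1$-tame, because
$e(J_1+1)^2\leq e^{J_1}$. Since $4J_i^2\leq A_i$ and $S+1\leq e^{J_1}$,
\rp{gate}(1), \rp{tame}, and \re{eps} give the following rule for
$1\leq i\leq r$.
\begin{enumerate}
\item[$(*)$] A linear combination of at most $S+1$ elements, each of which is a
polynomial in one $J_i$-tame element, is $(65J_i^9+J_1)$-tame, hence
$J_{i+1}$-tame.
\end{enumerate}

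Suppose that $i\leq r$ is odd and that all elements of level $i$ are $J_i$-tame.
Consider a product $F_1\cdots F_n$ of such elements, with $n\leq S$. By
interpolation it is a linear combination of $n+1$ products $\prod_j(F_j+\tau)$.
We choose the values of $\tau$ so that each $F_j+\tau$ has a nonzero constant
term $c_j$. Then
$$\prod_{j=1}^n(F_j+\tau)=c_1\cdots c_n\exp(P),\qquad
P=\sum_{j=1}^n\log\frac{F_j+\tau}{c_j},$$
and $P$ is $J_{i+1}$-tame by $(*)$. A product gate with $n$ inputs accounts for
$n+1$ wires, counting one that leaves it. So every gate of level $i+2$ is a
linear combination of at most $S+1$ elements $\exp(P)$, where $P$ is
$J_{i+1}$-tame and has no constant term. If $i<r$, a second application of $(*)$
shows that this gate is $J_{i+2}$-tame. By induction, the output is a linear
combination of at most $S+1$ elements $\exp(P)$ with $J_{r+1}$-tame exponents.

Fix one such $P$ and write $P=P'+P''$, where $P'$ collects the components of
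weight zero and degree at most $4J_{r+1}^2$. Then $P''$ is $J_{r+1}$-tame, and
by \rp{gate}(1) it satisfies the hypothesis of \rp{tame} with
$\varepsilon=\varepsilon_r$. Hence $\exp(P'')$ is $J$-tame for $J=J_{r+2}$.
Write the weight zero part of $\exp(P'')$ as $Q+R'$, where $Q$ collects the
components of degree at most $3J^2$. By tameness, $\|R'\|\leq e^{-2J}$.

Since $\exp(P')\in\cA_0$, the weight zero part of $\exp(P)$ equals
$\exp(P')Q+\exp(P')R'$, and $\|\exp(P')R'\|\leq e^{-2J}$ by \re{norm}. It
remains to add up these expressions and to note that $(S+1)e^{-2J}\leq e^{-k^3}$
and $4J_{r+1}^2\leq3J^2\leq m$.
\end{proof}

\subsection{The lower bound}
Take $k$ disjoint blocks of variables, and let $q_b$ and $a_b$ be the copies of
$q$ and $a$ in the $b$-th block. Let $\hat a_b$ be obtained from $a_b$ by
replacing every variable $x$ with a sum $x'+x''$ of two new variables. Since $r$
is odd, $\hat a_b$ is still a product of $2^{O(k)}$ formulas of depth $r$ and
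size $2^{O(k)}$.

\begin{Th}\label{T:lower}
Let $G$ be a univariate polynomial with at least $m$ and at most $2m$ terms.
Then every circuit of depth at most $2\Delta+2$ computing
$G(\hat a_1)\cdots G(\hat a_k)$ has size at least $2^{k^2-O(k\log k)}$.
\end{Th}

\begin{proof}
We may assume that the circuit has depth exactly $2\Delta+2$ and size
$S\leq2^{k^2}$. Its bottom gates compute monomials. In each pair $x',x''$ set
one variable, chosen independently at random, to zero, and rename the other one
$x$. A monomial in more than $k^3$ distinct variables survives with probability
at most $2^{-k^3}$, so some choice kills all such bottom gates. After this
choice the gates of the second layer have degree at most $k^3$ in $\cA$, and the
output is
$$\Phi=\prod_{b=1}^k\varphi(q_b)\in\cA_0,\qquad\text{where }\
\varphi(u)=G(e^u).$$
Thus \rp{structure} gives
\begin{equation}\label{e:Phi}
\Phi=R+\sum_{j=1}^{S+1}\exp(P_j)\,Q_j.
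\end{equation}

For $\eta\in\Z^k$ let $F_{[\eta]}$ denote the component of $F$ which has degree
$\eta_b$ in the $b$-th block for every $b$; it is zero if some $\eta_b<0$. Let
$\theta_b$ be the derivation of $\cA$ which multiplies $F_{[\eta]}$ by $\eta_b$.
To each $F\in\cA_0$ we attach the matrix $H(F)$ over $\cA_0$ with entries
$$H(F)_{(\alpha,\beta),\kappa}
=\big(\theta_1^{\alpha_1}\cdots\theta_k^{\alpha_k}F\big)_{[\delta(\kappa-\beta)]}.$$
Here $\alpha,\beta,\kappa$ run over the integer points of $[0,m)^k$,
$[0,m^2)^k$, and $[0,L)^k$, respectively. The matrix depends linearly on $F$. We
will estimate its weighted rank for each term of \re{Phi}.

First, let $F=\exp(P)Q$ be one of the terms of the sum. Then
$\theta^\alpha F=\exp(P)Q_\alpha$, where $Q_\alpha\in\cA_0$ has degree at most
$m(|\alpha|+1)\leq km^2$. Therefore
$$H(F)_{(\alpha,\beta),\kappa}
=\sum_\eta(Q_\alpha)_{[\eta-\delta\beta]}\,(\exp P)_{[\delta\kappa-\eta]},$$
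where $\eta$ runs over the nonnegative integer vectors with
$|\eta|\leq2\delta km^2$. This writes $H(F)$ as a product of two matrices over
$\cA_0$, and (R2) gives
\begin{equation}\label{e:good}
\rho\big(H(\exp(P)Q)\big)\leq\binom{2\delta km^2+k}{k}\leq(9\delta m^2)^k.
\end{equation}

Second, $H(R)$ has $(m^3L)^k$ entries. Each nonzero entry is a scalar multiple
of some $R_{[\eta]}$ with $0\leq\eta_b<\delta L$. Taking this component in a
decomposition \re{decomp} of $R$ replaces each product by at most $(\delta L)^k$
products with the same weights. So $\rho(R_{[\eta]})\leq(\delta L)^k\|R\|$, and
by (R1)
\begin{equation}\label{e:error}
\rho(H(R))\leq(\delta m^3L^2)^k\,e^{-k^3}\leq1.
\end{equation}

Now we bound $\rho(H(\Phi))$ from below. Let $M$ be the complex $m^3\times L$
matrix whose rows list the first $L$ Taylor coefficients of the functions
$$u^{h}\Big(u\frac{d}{du}\Big)^{i}\varphi(u),\qquad 0\leq i<m,\quad
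0\leq h<m^2.$$
We claim that $\rank M=m^3$. A nontrivial linear combination of these functions
has the form $\sum_{i<m}p_i(u)\varphi^{(i)}(u)$, where the polynomials $p_i$
have degree less than $2m^2$ and are not all zero. If $G=\sum_jc_ju^j$, it
equals
$$\sum_jc_j\Big(\sum_{i<m}p_i(u)\,j^i\Big)e^{ju}.$$
The inner sum is a nonzero polynomial in $j$ of degree less than $m$ over
$\C[u]$, so it is nonzero for at least one exponent $j$ of $G$. The exponentials
are linearly independent over $\C[u]$, hence our function is nonzero. It is
annihilated by $\prod_{c_j\neq0}(d/du-j)^{2m^2}$, a monic operator of order at
most $L$. So its first $L$ Taylor coefficients cannot all vanish, which proves
the claim.

Since $q_b$ is homogeneous of degree $\delta$, the entry of $H(\Phi)$ in
position $((\alpha,\beta),\kappa)$ is the corresponding entry of $M^{\otimes k}$
times $\delta^{|\alpha|}\prod_bq_b^{\kappa_b-\beta_b}$. (Both entries are zero
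if $\kappa_b<\beta_b$ for some $b$.) Multiply row $(\alpha,\beta)$ by
$\delta^{-|\alpha|}\prod_bq_b^{\beta_b}$ and column $\kappa$ by
$\prod_bq_b^{L-\kappa_b}$. The result is $(q_1\cdots q_k)^LM^{\otimes k}$. By
(R2), (R3), and \rp{gate}(2),
\begin{equation}\label{e:hard}
\rho(H(\Phi))\geq\big(\rho(q^L)\rank M\big)^k\geq(m^3/4)^k.
\end{equation}

Finally, \re{Phi}--\re{hard} imply $(m^3/4)^k\leq(S+1)(9\delta m^2)^k+1$, and so
$$S+2\geq\Big(\frac{m}{36\,\delta}\Big)^k=2^{k^2-O(k\log k)}.$$
\end{proof}


\section{Application}

We now substitute the product gates $\hat a_b$ into \re{sparse}. One extra
variable $x_0$ makes the hard factor irreducible.

\begin{Th}\label{T:factor}
For every $\Delta\geq1$ and all large $k$, the nonzero polynomial
$$f=\prod_{b=1}^k(\hat a_b^{\,m}-1)+x_0\prod_{b=1}^k(\hat a_b-1)$$
has a formula of depth $2\Delta+1$ and size $s=2^{O(k)}$. It has the irreducible
factor
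$$g=x_0+\prod_{b=1}^k(1+\hat a_b+\dots+\hat a_b^{\,m-1}),$$
and every circuit of depth at most $2\Delta+2$ computing $g$ has size at least
$2^{k^2-O(k\log k)}=s^{\Omega(\log s)}$.
\end{Th}

\begin{proof}
Expanding, we write $f$ as a signed sum of $2^{k+1}$ monomials in $x_0$ and the
$\hat a_b$, of degree at most $km$. Each of them is a product of $2^{O(k)}$
formulas of depth $r$ and size $2^{O(k)}$. This gives a formula of depth
$r+2=2\Delta+1$.

By \re{sparse}, $f=g\prod_b(\hat a_b-1)$. Here $\hat a_b\neq1$, since $q\neq0$
in $\cA$ by \rp{gate}(2). The polynomial $g$ is monic of degree one in $x_0$, so
it is irreducible. To get the lower bound, set $x_0=0$ and apply \rt{lower} to
$G=1+u+\dots+u^{m-1}$.
\end{proof}

Together with \rt{upper}, this has the following consequences for families of
polynomials.

\begin{Cor}
Let $\Delta\geq1$. The least product-depth in which all factors of polynomial
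size circuits of product-depth $\Delta$ have circuits of polynomial size is
$\Delta+1$. The least such depth is $2\Delta+3$.
\end{Cor}

\begin{Cor}
For every $D\geq3$, neither the polynomial size circuits of depth $D$ nor the
polynomial size formulas of depth $D$ are closed under taking factors, or under
exact division.
\end{Cor}

Indeed, choose $\Delta$ with $D\in\{2\Delta+1,2\Delta+2\}$, and note that the
cofactor $\prod_b(\hat a_b-1)$ also has a formula of depth $2\Delta+1$ and size
$2^{O(k)}$. Another choice of $G$, taken from an example of Schinzel \cite{Sch},
covers greatest common divisors.

\begin{Cor}
For every $D\geq3$, the polynomial size circuits of depth $D$ are not closed
under taking the greatest common divisor of two polynomials.
\end{Cor}

\begin{proof}
Let $G_1=u^{m(m+1)}-1$ and $G_2=(u^m-1)(u^{m+1}-1)$. Their greatest common
divisor $G=(1+u+\dots+u^{m-1})(u^{m+1}-1)$ has $2m$ terms. As in \rt{factor},
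$\prod_bG_1(\hat a_b)$ and $\prod_bG_2(\hat a_b)$ have formulas of depth
$2\Delta+1$ and size $2^{O(k)}$. The polynomials $(G_1/G)(\hat a_b)$ and
$(G_2/G)(\hat a_{b'})$ are coprime. For $b=b'$ this follows from B\'ezout's
identity, and for $b\neq b'$ they have no variable in common. So the greatest
common divisor of the two products is $\prod_bG(\hat a_b)$, and \rt{lower}
applies.
\end{proof}

\begin{Rem}
Our convention that the output is a sum gate does not affect \rt{factor}. Since
$g$ is irreducible, a product gate computing $g$ has a nonzero scalar multiple
of $g$ among its inputs.
\end{Rem}


\section{A note on size}\label{S:param}

The polynomials in \rt{factor} have degree and number of variables $2^{O(k)}$,
so the gap is superpolynomial in all the usual parameters. For this family the
lower bound is essentially exact, and approximation does not help.

\begin{Prop}
The least size of a circuit of depth $2\Delta+1$ or $2\Delta+2$ computing the
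factor $g$ of \rt{factor} is $2^{(1+o(1))k^2}$. The same is true if $g$ is only
required to be a coefficientwise limit of polynomials with circuits of the given
depth and size.
\end{Prop}

\begin{proof}
Expanding $g$ into $m^k+1$ monomials in $x_0$ and the $\hat a_b$ gives a formula
of depth $2\Delta+1$ and size $2^{k^2+O(k)}$.

Conversely, take a sequence of circuits of depth $2\Delta+2$ and size at most
$S\leq2^{k^2}$ whose outputs tend to $g$, and set $x_0=0$. There are finitely
many restrictions in the proof of \rt{lower}, so one of them works along a
subsequence. Let $F_1,F_2,\dots\in\cA_0$ be the weight zero parts of the
restricted outputs. By \rp{structure}, \re{good}, and \re{error}, we have
$\rho(H(F_n))\leq(S+1)(9\delta m^2)^k+1$. Since $F_n\to\Phi$ and ranks cannot
increase in the limit, the same bound holds for $\Phi$. We finish with
\re{hard}, as before.
\end{proof}

Several questions remain. For even $D\geq4$, our results place the depth needed
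for the factors of circuits of depth $D$ between $D+1$ and $D+3$, without
determining it. Both of our constructions split univariate polynomials into
linear factors, so we make no claim over $\mathbb Q$, where the theorem of
\cite{BKR} does hold. Finally, our gap is quasi-polynomial because the gap in
\re{sparse} is, and we do not know whether a larger one is possible.


\section{Examples}\label{S:ex}

We close by writing out the first case of the construction, and by showing why
its two main ingredients are needed.

\begin{Ex}
Let $\Delta=1$. Then $r=1$ and $A_1=k^9$, and the variables of types $y$ and $z$
have weights $1$ and $-k^{-9}$. We get
$$q=\sum_{j=1}^N(y_{j1}+\dots+y_{jN})(z_{j1}+\dots+z_{jN})^{k^9},$$
and each $\hat a_b$ is a product of affine forms. So the polynomial $f$ of
\rt{factor} is a sum of $2^{k+1}$ products of $2^{O(k)}$ affine forms. Its
factor $g$ has a formula of depth five and size $2^{O(k)}$, which can be read
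off from the definition. In depth three or four it needs size
$2^{(1+o(1))k^2}$.
\end{Ex}

\begin{Ex}
Not every product gate can play the role of $\hat a_b$. If we substitute
monomials $u_b$ into \re{sparse}, then $\prod_b(1+u_b+\dots+u_b^{m-1})$ is the
product of the binomials $u_b-\zeta$, where $\zeta^m=1$ and $\zeta\neq1$. This
is a small formula of depth four. For the gates $\hat a_b$ the same splitting
costs an extra layer of products, and \rt{lower} shows that no other expression
avoids this cost.
\end{Ex}

\begin{Ex}
The weighted rank of $\Phi$ alone cannot prove \rt{lower}. The single product
gate $a_1\cdots a_k$ equals $\exp(q_1+\dots+q_k)$ in $\cA$. This is a unit of
weight zero, so its weighted rank is $1$, the largest value possible. The matrix
$H$ does separate the two elements. For $\exp(q_1+\dots+q_k)$ its weighted rank
is at most $(9\delta m^2)^k$ by \re{good}, whereas for $\Phi$ it is at least
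$(m^3/4)^k$ by \re{hard}.
\end{Ex}


\end{document}
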